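\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\sd}{\mathsf{d}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{Tr}

\title[A converse to the Verlinde formula]{A converse to the Verlinde formula for vertex operator algebras}
\author{Claude}
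\date{Autonomous unpublished manuscript}
\subjclass{Primary 17B69, 18M20, 81R10}

\begin{document}
\numberwithin{equation}{section}

\begin{abstract}
Let $V$ be a simple self-contragredient vertex operator algebra of CFT type. By theorems of Zhu and Huang, if $V$ is rational and $C_2$-cofinite, then its characters transform by an $S$-matrix which satisfies the Verlinde formula. Here, we prove a converse. Suppose a finite family of irreducible modules containing $V$ has these two properties and has a unique member of least conformal weight. Then $V$ is rational and $C_2$-cofinite, and the family contains every irreducible module. No unitarity, finite generation, cofiniteness, or tensor category structure is assumed. The result follows from a general inequality: the global dimension of any family of $V$-modules is at most $D^2$, where $D=\limsup_{t\to0}H(t)/H(2t)^2$ and $H(t)=\tr_Ve^{-tL_0}$. We show that equality forces $V$ to be strongly rational, and that equality in a version for non-semisimple modules forces $V$ to be $C_2$-cofinite.
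\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rational conformal field theories are usually recognized from two kinds of data: finitely many characters which transform among themselves under $\tau\mapsto-1/\tau$, and fusion rules which this transformation diagonalizes \cite{Ve,MS}. The mathematical theory starts from different conditions. A vertex operator algebra $V$ is \emph{rational} if its $\NN$-gradable weak modules are semisimple, and it is \emph{$C_2$-cofinite} if $C_2(V)=\mathrm{span}\{a_{-2}b\,|\,a,b\in V\}$ has finite codimension. It is \emph{strongly rational} if it has both properties and is also simple, self-contragredient, and of CFT type. For such $V$, Zhu proved modularity of characters \cite{Zh}, and Huang proved the Verlinde formula \cite{Hu1} and showed that $V$-modules form a modular tensor category \cite{Hu2}.

Cofiniteness conditions are also the starting point in logarithmic conformal field theory. For instance, McRae and Yang \cite{MY} determined the tensor category of $C_1$-cofinite Virasoro modules at central charge $13-6p-6p^{-1}$, and from it they recovered the fusion rules and projective modules of the triplet algebra $\cW(p)$. The $C_2$-cofiniteness of $\cW(p)$ enters their work as an input from \cite{AM}. This raises the question of whether cofiniteness can be deduced from representation theory. The best-known form of the question is Zhu's conjecture that rationality implies $C_2$-cofiniteness. For simple $V$ of CFT type, the following results have been obtained recently:
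\begin{enumerate}
\item If $V$ is rational and strongly finitely generated, and its irreducible modules are $C_1$-cofinite, then $V$ is $C_2$-cofinite \cite{Liu}. Dong, Gao, Ren, and Zhu \cite{DGRZ} showed that strong finite generation and a finite-dimensional Zhu algebra suffice.
\item If $V$ is unitary, then rationality and $C_2$-cofiniteness are equivalent \cite{DRXZ}.
\item If $V$ is $C_2$-cofinite and the one-point trace functions of its irreducible modules span a modular invariant space, then $V$ is rational \cite{WY}.
\end{enumerate}
Each of these assumes either unitarity or a finiteness property of the vertex operator itself.

In this work, we derive both rationality and $C_2$-cofiniteness from characters and fusion rules alone. For an irreducible module $M$, write $M'$ for its contragredient and $\chi_M(\tau)=\tr_Me^{2\pi i\tau(L_0-c/24)}$ for its character. Our main result is the following:

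\begin{thm}\label{thm:Verlinde}
Let $V$ be a simple self-contragredient vertex operator algebra of CFT type. Let $M_0=V,M_1,\ldots,M_r$ be pairwise non-isomorphic irreducible $V$-modules, closed under contragredients, say $M_i'\cong M_{i'}$. Assume that:
\begin{enumerate}
\item The characters converge on the upper half plane, and $\chi_{M_i}(-1/\tau)=\sum_jS_{ij}\chi_{M_j}(\tau)$ for a symmetric matrix $S$ with $(S^2)_{ij}=\delta_{i'j}$ and $S_{0j}\neq0$ for all $j$.
\item The space of intertwining operators of type $\binom{M_k}{M_i\,M_j}$ has dimension
\begin{equation*}
N_{ij}^k=\sum_{l=0}^r\frac{S_{il}S_{jl}S_{k'l}}{S_{0l}}.
\end{equation*}
\item The lowest conformal weight of one module $M_o$ has strictly smaller real part than those of the others.
\end{enumerate}
Then $V$ is strongly rational, and every irreducible $V$-module is isomorphic to some $M_i$.
\end{thm}

Condition (3) holds with $o=0$ in the usual situation that $M_1,\ldots,M_r$ have positive weights. Subject to (3), the theorem combines with \cite{Zh,Hu1} to show that strong rationality is \emph{equivalent} to (1) and (2).

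We deduce Theorem \ref{thm:Verlinde} from an inequality which holds for every simple self-contragredient $V$ of CFT type. Set
\begin{equation*}
H(t)=\sum_{n\geq0}(\dim V_n)e^{-tn},\qquad D=\limsup_{t\to0^+}\frac{H(t)}{H(2t)^2},
\end{equation*}
with $D=\infty$ if $H(t)$ diverges for some $t>0$. By a module we mean a grading-restricted generalized module of finite length. Let $f$ be a finitely supported function from isomorphism classes of irreducible $V$-modules to $\RR_{\geq0}$, extended to all modules by summing over composition factors. We call $f$ a \emph{fusion weight} if for all irreducible $M,X$ in its support, there is a surjective (logarithmic) intertwining operator of some type $\binom{Q}{M\,X}$ with
\begin{equation*}
f(M)f(X)\leq f(Q).
\end{equation*}
Frobenius-Perron dimension in a finite tensor category of $V$-modules is an example. We extend $f$ additively to $V\otimes V$-modules with composition factors of the form $M\otimes X$ by setting $f(M\otimes X)=f(M)f(X)$. Finally, for a $V$-module $M$, let $B(M)$ be the smallest $V\otimes V$-submodule of $M\otimes M'$ whose completion contains all operators $Y_M(v,-1)$, $v\in V$.

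\begin{thm}\label{thm:main}
Let $V$ be a simple self-contragredient vertex operator algebra of CFT type, and let $f$ be a fusion weight. Then:
\begin{enumerate}
\item We have $f(B(M))\leq D^2$ for every $V$-module $M$. In particular,
\begin{equation}\label{eqn:global}
\sum_{M\ \mathrm{irreducible}}f(M)f(M')\leq D^2.
\end{equation}
\item If $f(B(M))=D^2$ for some $V$-module $M$, then $V$ is $C_2$-cofinite.
\item If equality holds in \eqref{eqn:global}, then $V$ is strongly rational and $f$ is non-zero on every irreducible $V$-module.
\end{enumerate}
\end{thm}

Our proof uses only rational correlation functions on the sphere. We form large determinants of such functions and compare their orders at three or four points. In Section \ref{sec:dimension}, this leads to a numerical invariant $\delta$ of $V\otimes V$-modules which is submultiplicative under fusion and is bounded below by every fusion weight. In Section \ref{sec:inequality}, we bound $\delta(B(M))$ in terms of the map $a\otimes b\mapsto Y(a,1)Y(b,-1)\vac$, which proves the inequality. Section \ref{sec:equality} treats the case of equality. Roughly speaking, equality says that almost all of $V_k$ is spanned by products of two vectors of total weight close to $k/2$. We show that a single functional of high weight on $V/C_2(V)$ produces a positive proportion of exceptions (Proposition \ref{prop:obstruction}). This argument does not require a point of the associated variety, so it also rules out an infinitely generated algebra $V/C_2(V)$ whose positive-weight elements are all nilpotent.

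Several ideas come from earlier work. Theorem \ref{thm:main} is modeled on the theory of conformal nets. There, the global dimension of a completely rational net equals its $\mu$-index \cite{KLM}, which is computed by the twisted sector of the flip on the tensor square \cite{LX} and which appears in the constant term of character asymptotics \cite{KL}. The operators $Y(a,z)Y(b,-z)$ are, up to a change of coordinate, those of the permutation twisted modules of \cite{BDM}, and $D$ is the quantum dimension \cite{DJX} of such a module. These twisted modules are used in a different way in \cite{DRXZ}. The modules $B(M)$ come from Li's regular representation \cite{Li}. A determinant degree count of the kind used in Lemma \ref{lem:Gram} appears in \cite[Proposition C.1]{CPG}, where it gives $H(t)\geq H(2t)^2$ for the chiral algebras studied there.

Our results fall short of Zhu's conjecture in full generality: we do not show that the characters of an arbitrary rational vertex operator algebra converge or obey the Verlinde formula. For self-contragredient algebras of CFT type satisfying (3), Theorem \ref{thm:Verlinde} shows that this is all that remains to be proved.

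\section{Preliminaries}

This section fixes notation and records some elementary facts on intertwining maps and determinants. From now on, $V$ is simple, self-contragredient, and of CFT type. Both theorems are trivial for $V=\CC\vac$, so we assume $V\neq\CC\vac$; then $V$ is infinite dimensional. We also assume that $H(t)$ converges for all $t>0$. We write $W=V\otimes V$.

\subsection{Modules and intertwining maps}

Let $M$ be a module for $V$ or $W$. We give $M$ the $\ZZ$-grading in which $M(k)$ is the sum of the generalized $L_0$-eigenspaces $M_{[h]}$ with $\lfloor\mathrm{Re}\,h\rfloor=k$. The spaces $M(k)$ are finite dimensional and vanish for $k$ sufficiently negative. We write $\sd$ for the grading operator, $\overline{M}=\prod_kM(k)$, and $\varphi_k$ for the degree-$k$ component of $\varphi\in\overline{M}$. For homogeneous $a$,
\begin{equation}\label{eqn:scaling}
Y(a,z)=z^{-\wt a}z^{\sd}\,Y(a,1)\,z^{-\sd}.
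\end{equation}
Tensor products of irreducible $V$-modules are irreducible $W$-modules \cite[Section 4.7]{FHL}.

We use rationality, commutativity, and associativity \cite[Sections 3.5 and 4.5]{FHL} throughout. That is, $\langle m',Y(a_1,z_1)\cdots Y(a_n,z_n)m\rangle$ is an expansion of a rational function with poles only at $z_i=0$ and $z_i=z_j$. This function does not depend on the order of the vertex operators, and its expansions as some of the points collide are given by the corresponding iterates. Whenever we specialize the $z_i$, we do so in this rational function.

An \emph{intertwining map} of type $\binom{Q}{M\,X}$ is a linear map $I:M\otimes X\to\overline{Q}$ such that, for every $a$ in the algebra and all $y\in Q'$, $u\in M$, $x\in X$, the series
\begin{equation}\label{eqn:three}
\langle y,Y(a,z)I(u\otimes x)\rangle,\qquad\langle y,I(Y(a,z-1)u\otimes x)\rangle,\qquad\langle y,I(u\otimes Y(a,z)x)\rangle
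\end{equation}
are the expansions at $\infty$, $1$, and $0$ of one element of $\CC[z^{\pm1},(z-1)^{-1}]$. By the Jacobi identity, an intertwining operator $\cY$ gives an intertwining map $u\otimes x\mapsto\cY(u,1)x$ \cite{HLZ}.

We call a linear map into $\overline{Q}$ \emph{dense} if no non-zero $y\in Q'$ annihilates its image. Equivalently, its composition with each projection $\overline{Q}\to\bigoplus_{k\leq n}Q(k)$ is surjective.

\begin{lem}\label{lem:dense}
A surjective intertwining operator gives a dense intertwining map. If $I$ is a dense intertwining map and $u$ generates $M$, then $x\mapsto I(u\otimes x)$ is dense.
\end{lem}
\begin{proof}
If one of the series \eqref{eqn:three} vanishes, then all three do. Hence the annihilator in $Q'$ of the image of $I$ is a submodule. It is therefore spanned by generalized $L_0$-eigenvectors. For a surjective intertwining operator, the conformal weight components of the vectors $I(u\otimes x)$ span $Q$ \cite[Section 2.2]{MY}, so the annihilator is $0$. Similarly, for fixed $y$, the vectors $u$ with $\langle y,I(u\otimes X)\rangle=0$ form a submodule of $M$, which gives the second assertion.
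\end{proof}

\subsection{Matrix coefficients}

For $b\in V$, set $b^z=e^{zL_1}(-z^{-2})^{L_0}b$, so that $(b^z)^{1/z}=b$ and $\langle Y_{M'}(b,z)m',m\rangle=\langle m',Y_M(b^z,z^{-1})m\rangle$. Given a $V$-module $M$, define
\begin{equation*}
I_M:V\to\overline{M\otimes M'},\qquad\langle m'\otimes m,I_M(x)\rangle=\langle m',Y_M(x,-1)m\rangle.
\end{equation*}
Then for $a,b,x\in V$,
\begin{equation}\label{eqn:regular}
\langle m'\otimes m,Y(a\otimes b,z)I_M(x)\rangle=\langle m',Y(a,z)Y(x,-1)Y(b^z,z^{-1})m\rangle.
\end{equation}
The right side is a rational function whose finite poles lie in $\{0,\pm1\}$, and the left side is its expansion at $\infty$.

\begin{lem}\label{lem:BM}
The annihilator $K\subseteq M'\otimes M$ of $I_M(V)$ is a $W$-submodule. Thus $B(M)'=(M'\otimes M)/K$, and $I_M:V\to\overline{B(M)}$ is dense. If $X$ is an irreducible direct summand of $M$, then $X'\otimes X$ embeds in $B(M)'$.
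\end{lem}
\begin{proof}
Let $y\in K$. By \eqref{eqn:regular}, the expansion of $\langle y,Y(a\otimes\vac,z)I_M(x)\rangle$ at $z=-1$ is $\langle y,I_M(Y(a,z+1)x)\rangle=0$. So this rational function vanishes, and $K$ is stable under the first factor of $W$. The same argument applies to the second factor. It follows that $B(M)=K^\perp$. For the last assertion, $K\cap(X'\otimes X)$ is a submodule of an irreducible $W$-module, and it is proper because $I_M(\vac)$ is the canonical pairing.
\end{proof}

\subsection{Initial terms and determinants}

Let $M$ be any $\ZZ$-graded vector space which is bounded below and has finite-dimensional homogeneous components. The \emph{initial term} of a non-zero vector of $\overline{M}$ is its non-zero component of least degree. The initial terms of a finite-dimensional subspace of $\overline{M}$ span a graded subspace of $M$ of the same dimension, which we call its \emph{initial subspace}. For a family $\varphi=(\varphi^1,\ldots,\varphi^N)$ in $\overline{M}$, define
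\begin{equation*}
\ell(\varphi)=\min\{k_1+\cdots+k_N\,|\,\det\langle y_i,\varphi^j\rangle\neq0\text{ for some }y_i\in M(k_i)^*\}.
\end{equation*}
This is $+\infty$ if $\varphi$ is linearly dependent. Otherwise, Gaussian elimination shows that $\ell(\varphi)$ is the sum of the degrees of a homogeneous basis of the initial subspace of $\mathrm{span}\,\varphi$.

\begin{lem}\label{lem:order}
Suppose the components of $\varphi^1(z),\ldots,\varphi^N(z)\in\overline{M}$ are rational functions of $z$ which are regular at $z_0$. Let $\eta$ be a local coordinate at $z_0$ and let $\psi_{i,k}\in M(k)^*[[\eta]]$. Then for all $\tau\in\CC$ outside a countable set,
\begin{equation*}
\ord_{z_0}\det\Big(\sum_k\eta^k\langle\psi_{i,k},\varphi^j(z)\rangle\Big)_{i,j}\geq\ell(\varphi(\tau)).
\end{equation*}
\end{lem}
\begin{proof}
Fix a homogeneous basis of the graded dual of $M$. By multilinearity in the rows, the determinant is an $\eta$-adically convergent $\CC[[\eta]]$-linear combination of terms $\eta^{k_1+\cdots+k_N}\det\langle y_i,\varphi^j(z)\rangle$, where $y_i$ is a basis vector of degree $k_i$. There are countably many such minors. Take $\tau$ away from the poles of the components of $\varphi$ and from the zeros of the non-zero minors.
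\end{proof}

Fix a basis of $W$ consisting of tensor products of homogeneous vectors. For $w\in\NN$, let $C_w$ be the set of basis vectors of weight at most $w$, let $W_{\leq w}$ be its span, and put
\begin{equation*}
N_w=|C_w|,\qquad m_w=\sum_{c\in C_w}\wt c.
\end{equation*}
The notation $O(N_w)$ always refers to a constant independent of $w$. We average a sequence $(a_w)$ by
\begin{equation*}
\langle a_w\rangle_t=\frac{1-e^{-2t}}{H(2t)^2}\sum_{w\geq0}a_we^{-2tw}.
\end{equation*}
Thus $\langle N_w\rangle_t=1$ and $\langle m_w\rangle_t<\infty$. We also write $D_t=H(t)/H(2t)^2$. The next lemma says that many linearly independent vectors of $V$ cannot all have small weight:

\begin{lem}\label{lem:entropy}
Let $\varphi^{c,j}\in\overline{V}$ be given for all basis vectors $c$ of $W$ and $1\leq j\leq r$. Let $\varphi_{\leq w}$ be the subfamily with $c\in C_w$. Then
\begin{equation*}
t\big\langle\tfrac1r\ell(\varphi_{\leq w})-2m_w\big\rangle_t\geq\log r-\log D_t.
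\end{equation*}
\end{lem}
\begin{proof}
We may assume that the left side is finite. The initial subspaces of the spans of the $\varphi_{\leq w}$ then form a flag in $V$, with dimensions $rN_w$. Choose a homogeneous basis $\{s_\alpha\}$ of their union adapted to this flag. Let $k_\alpha=\wt s_\alpha$, and let $e_\alpha$ be the index $w$ at which $s_\alpha$ first appears. The numbers $e^{-2te_\alpha}/(rH(2t)^2)$ define a probability measure on the set of indices $\alpha$. For the random variable $\xi_\alpha=t(2e_\alpha-k_\alpha)$, we have
\begin{equation}\label{eqn:xi}
\EE\,\xi=t\big\langle2m_w-\tfrac1r\ell(\varphi_{\leq w})\big\rangle_t,\qquad\EE\,e^\xi=\frac{\sum_\alpha e^{-tk_\alpha}}{rH(2t)^2}\leq\frac{D_t}{r}.
\end{equation}
The lemma now follows from Jensen's inequality $\EE\,\xi\leq\log\EE\,e^\xi$.
\end{proof}

\section{A dimension function for \texorpdfstring{$V\otimes V$}{VxV}-modules}\label{sec:dimension}

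In this section, we attach a number $\delta(M)$ to each $W$-module and show that it dominates every fusion weight. We repeatedly use the fact that the degree at $\infty$ of a non-zero rational function equals the sum of its orders at all finite points.

\subsection{A first degree count}

For $c=a\otimes b\in W$, define the operator $Y^\sigma(c,z)=Y(a,z)Y(b,-z)$ from $V$ to $\overline{V}$, and extend linearly in $c$. These operators also satisfy \eqref{eqn:scaling}. We treat two cases together: either $p=1$, $M$ is a $W$-module, and $Y^{(p)}=Y_M$; or $p=2$, $M=V$, and $Y^{(p)}=Y^\sigma$.

\begin{lem}\label{lem:Gram}
Let $u\in M(n)$ and $x\in M(n)^*$ be non-zero. Each of the two families $(Y^{(p)}(c,1)u)_{c\in C_w}$ in $\overline{M}$ and $(x\circ Y^{(p)}(c,1))_{c\in C_w}$ in $\overline{M'}$ satisfies
\begin{equation*}
\ell\leq p\,m_w+nN_w.
\end{equation*}
In particular, both families are linearly independent.
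\end{lem}
\begin{proof}
Each assertion involves only one of $u$ and $x$, so we may assume $\langle x,u\rangle=1$. Set
\begin{equation*}
\Gamma_{c',c}(z)=\langle x,Y^{(p)}(c',1)Y^{(p)}(c,z)u\rangle,\qquad\Delta(z)=\det(\Gamma_{c',c}(z))_{c',c\in C_w}.
\end{equation*}
The non-zero finite poles of $\Gamma_{c',c}$ lie at $z^p=1$ and have order at most $\wt c+\wt c'$.

We first show that $\Delta\neq0$. For homogeneous $a,a'\in V$, define $\beta(a,a')$ by $a_{\wt a+\wt a'-1}a'=\beta(a,a')\vac$. In terms of the invariant bilinear form with $(\vac,\vac)=1$,
\begin{equation*}
\beta(a,a')=(\vac,Y(a,1)a')=(e^{L_1}(-1)^{L_0}a,\,e^{L_1}a').
\end{equation*}
So $\beta\otimes\beta$ is nondegenerate on $W_{\leq w}$. For $c=a\otimes b$ and $c'=a'\otimes b'$, the value of $(z-1)^{\wt c+\wt c'}\Gamma_{c',c}(z)$ at $z=1$ is $\beta(a,a')\beta(b,b')$, multiplied by $(-1)^{\wt b+\wt b'}$ when $p=2$. This matrix is invertible, as required.

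By commutativity and homogeneity, $\Gamma_{c',c}(z)=z^{-\wt c-\wt c'}\Gamma_{c,c'}(z^{-1})$. Therefore
\begin{equation*}
-2m_w-\ord_0\Delta=\deg\Delta\geq\ord_0\Delta-2p\,m_w,
\end{equation*}
that is, $\ord_0\Delta\leq(p-1)m_w$. On the other hand, the expansion at $0$ is
\begin{equation*}
\Gamma_{c',c}(z)=z^{-\wt c-n}\sum_kz^k\big\langle(x\circ Y^{(p)}(c',1))_k,(Y^{(p)}(c,1)u)_k\big\rangle.
\end{equation*}
Lemma \ref{lem:order}, applied to this matrix and to its transpose, gives $\ord_0\Delta\geq\ell-m_w-nN_w$ for each of the two families.
\end{proof}

\subsection{The dimension function}

Fix a sequence of positive numbers $t$ tending to $0$ and a non-principal ultrafilter on its index set. We write $\lim_t$ for the limit in $[-\infty,\infty]$ along this ultrafilter. The sequence is arbitrary until Section \ref{sec:equality}.

\begin{defi}
For a $W$-module $M$ and $\bu=(u_1,\ldots,u_r)\in M^r$, let $\ell_w(\bu)$ be the value of $\ell$ on the family $(Y(c,1)u_j)_{c\in C_w,\,1\leq j\leq r}$. Set
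\begin{equation*}
\varepsilon(\bu)=\lim_t\,2t\big\langle\tfrac1r\ell_w(\bu)-m_w\big\rangle_t,\qquad\delta(M)=\sup_{r\geq1,\ \bu\in M^r}re^{-\varepsilon(\bu)}\in[0,\infty].
\end{equation*}
\end{defi}

A direct summand of $M$ clearly has dimension at most $\delta(M)$. Let $M^{ss}$ denote the direct sum of the composition factors of $M$.

\begin{lem}\label{lem:length}
For every $W$-module $M$, we have $\delta(M)\geq\delta(M^{ss})\geq\mathrm{length}(M)$.
\end{lem}
\begin{proof}
Split a composition series as graded vector spaces, so that $M=\bigoplus_jM^j$ and each $\bigoplus_{i\leq j}M^i$ is a submodule. Let $g_\tau$ act on $M^j$ by $\tau^j$. Then $g_\tau^{-1}Y_M(c,1)g_\tau$ is polynomial in $\tau$, and its value at $\tau=0$ is $Y_{M^{ss}}(c,1)$. A minor which is non-zero at $\tau=0$ is non-zero for all but finitely many $\tau$. So for $\bu\in(M^{ss})^r$ and $\tau$ outside a countable set, $\ell_w(g_\tau\bu)$ computed in $M$ is at most $\ell_w(\bu)$ computed in $M^{ss}$, for all $w$. This proves the first inequality.

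For the second, let $r$ be the length and let $\bu$ consist of one non-zero homogeneous vector from each irreducible summand of $M^{ss}$. Lemma \ref{lem:Gram} gives $\ell_w(\bu)\leq rm_w+O(N_w)$, so $\varepsilon(\bu)\leq0$.
\end{proof}

To bound $\delta$ from above, we realize $\ell_w$ as the degree of a determinant:

\begin{lem}\label{lem:degree}
Let $Q$ be a $W$-module, $X$ a vector space, and $I:X\to\overline{Q}$ a dense linear map. Suppose $\bq\in Q^r$ has $\ell_w(\bq)<\infty$ for all $w$. Then there are $x_1(z),\ldots,x_r(z)\in X[z+z^{-1}]$, and for each $w$ there are $y_1,\ldots,y_{rN_w}\in Q'$, such that
\begin{equation*}
\Delta_w(z)=\det\big(\langle y_i,Y(c,z)I(x_j(z))\rangle\big)_{i,\,(c,j)\in C_w\times\{1,\ldots,r\}}\in\CC((z^{-1}))
\end{equation*}
is non-zero and has degree $\ell_w(\bq)-rm_w+O(N_w)$.
\end{lem}
\begin{proof}
Choose $n_0$ such that all components of the $q_j$ have degrees in $[-n_0,n_0]$. By density, for $|n|\leq n_0$ there are $x_{j,n}\in X$ such that $I(x_{j,n})$ agrees with $(q_j)_n$ in all degrees $\leq n_0$. Set $x_j(z)=\sum_n(z+z^{-1})^{n+n_0}x_{j,n}$. Then
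\begin{equation*}
z^{-\sd}I(x_j(z))\in z^{n_0}\big(q_j+z^{-1}Q[[z^{-1}]]\big).
\end{equation*}
So by \eqref{eqn:scaling}, for $y\in Q(k)^*$,
\begin{equation*}
\langle y,Y(c,z)I(x_j(z))\rangle\in z^{k-\wt c+n_0}\big(\langle y,Y(c,1)q_j\rangle+z^{-1}\CC[[z^{-1}]]\big).
\end{equation*}
Now take homogeneous $y_i$ which attain the minimum defining $\ell_w(\bq)$.
\end{proof}

\subsection{Behavior under fusion}

We can now prove that $\delta$ is submultiplicative:

\begin{prop}\label{prop:submult}
Let $M$ and $X$ be non-zero $W$-modules, with $M$ semisimple. If there is a dense intertwining map $I$ of type $\binom{Q}{M\,X}$, then $\delta(Q)\leq\delta(M)\delta(X)$.
\end{prop}
\begin{proof}
We may assume that $\delta(M)$ and $\delta(X)$ are finite. Irreducible $W$-modules are infinite dimensional by Lemma \ref{lem:Gram}, so we can choose $L_0$-eigenvectors with distinct eigenvalues, one from each irreducible summand of $M$. Their sum $u$ generates $M$. Let $\bq\in Q^r$ with $\varepsilon(\bq)<\infty$. By Lemma \ref{lem:dense}, we can apply Lemma \ref{lem:degree} to $x\mapsto I(u\otimes x)$. The resulting $\Delta_w$ lies in $\CC[z^{\pm1},(z-1)^{-1}]$.

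At $z=0$, the entries of the matrix expand as
\begin{equation*}
z^{-\wt c}\big\langle y_i,I\big(u\otimes z^{\sd}\,Y(c,1)z^{-\sd}x_j(z)\big)\big\rangle.
\end{equation*}
The vectors $z^{-\sd}x_j(z)$ become regular at $0$ after multiplication by a fixed power of $z$. So Lemma \ref{lem:order} gives
\begin{equation*}
\ord_0\Delta_w\geq\ell_w(\bx)-rm_w-O(N_w),
\end{equation*}
where $\bx=(\tau^{-\sd}x_j(\tau))_j\in X^r$ and $\tau$ is chosen outside a countable set, simultaneously for all $w$.

At $z=1$, with $\eta=z-1$, the entries expand as
\begin{equation*}
\eta^{-\wt c}\big\langle y_i,I\big(\eta^{\sd}\,Y(c,1)\eta^{-\sd}u\otimes x_j(z)\big)\big\rangle.
\end{equation*}
Here we apply Lemma \ref{lem:order} to the graded space $M^{\oplus r}$, assigning to the column $(c,j)$ the vector $Y(c,1)\eta^{-\sd}u$ in the $j$th copy. With $\widetilde{u}=(\tau-1)^{-\sd}u$, we get
\begin{equation*}
\ord_1\Delta_w\geq r\,\ell_w(\widetilde{u})-rm_w-O(N_w).
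\end{equation*}

Since $\deg\Delta_w\geq\ord_0\Delta_w+\ord_1\Delta_w$,
\begin{equation*}
\tfrac1r\ell_w(\bq)-m_w\geq\big(\tfrac1r\ell_w(\bx)-m_w\big)+\big(\ell_w(\widetilde{u})-m_w\big)-O(N_w).
\end{equation*}
After averaging and multiplying by $2t$, the error term tends to $0$. So $\varepsilon(\bq)\geq\varepsilon(\bx)+\varepsilon(\widetilde{u})$, and hence $re^{-\varepsilon(\bq)}\leq\delta(X)\delta(M)$.
\end{proof}

\begin{cor}\label{cor:lower}
If $f$ is a fusion weight, then $f(B(M))\leq\delta(B(M))$ for every $V$-module $M$.
\end{cor}
\begin{proof}
Let $\Sigma$ be the finite set of irreducible $W$-modules $X_1\otimes X_2$ with $f(X_1)f(X_2)>0$. For a $W$-module $Q$, let $Q^\Sigma$ be the sum of the summands of $Q^{ss}$ which lie in $\Sigma$. Then $\delta(Q^\Sigma)\leq\delta(Q)$ by Lemma \ref{lem:length}.

The tensor product of two dense intertwining maps for $V$ is a dense intertwining map for $W$, and direct sums of dense maps are dense. So if $A$ and $X$ are direct sums of modules in $\Sigma$, there is a dense intertwining map of type $\binom{Q}{A\,X}$ with $f(Q^\Sigma)=f(Q)\geq f(A)f(X)$.

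Take $A=B(M)^\Sigma$, which we may assume is non-zero. By induction and Proposition \ref{prop:submult}, for each $s\geq1$ there is a direct sum $A_s$ of modules in $\Sigma$ with $f(A_s)\geq f(A)^s$ and $\delta(A_s)\leq\delta(A)^s$. Lemma \ref{lem:length} now gives
\begin{equation*}
\delta(A)^s\geq\mathrm{length}(A_s)\geq\frac{f(A)^s}{\max_\Sigma f}.
\end{equation*}
Letting $s\to\infty$, we obtain $f(B(M))=f(A)\leq\delta(A)\leq\delta(B(M))$.
\end{proof}

\section{The global dimension inequality}\label{sec:inequality}

In this section, we bound $\delta(B(M))$ from above and prove Theorem \ref{thm:main}(1). We may assume $D<\infty$. Define
\begin{equation*}
J:W\to\overline{V},\qquad J(c)=Y^\sigma(c,1)\vac,
\end{equation*}
and let $\lambda_w$ be the value of $\ell$ on $(J(c))_{c\in C_w}$. Set
\begin{equation*}
D_*=\lim_tD_t,\qquad E=\lim_t\,t\langle2m_w-\lambda_w\rangle_t.
\end{equation*}
Lemma \ref{lem:Gram} and Lemma \ref{lem:entropy} (with $r=1$) show that
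\begin{equation}\label{eqn:E}
1\leq e^E\leq D_*\leq D.
\end{equation}

\begin{thm}\label{thm:upper}
For every $V$-module $M$, we have $\delta(B(M))\leq D_*e^E$.
\end{thm}
\begin{proof}
Let $\bq\in B(M)^r$ with $\varepsilon(\bq)<\infty$. By Lemma \ref{lem:BM}, we can apply Lemma \ref{lem:degree} to $I_M$. Lift the $y_i$ to $M'\otimes M$. By \eqref{eqn:regular}, the entry in row $i$ and column $(a\otimes b,j)$ is then a finite sum, over the terms $m'\otimes m$ of $y_i$, of rational functions
\begin{equation}\label{eqn:entry}
\langle m',Y(a,z)Y(x_j(z),-1)Y(b^z,z^{-1})m\rangle.
\end{equation}
So the finite poles of $\Delta_w$ lie in $\{0,\pm1\}$. We examine these three points in turn.

Since $x_j(z)=x_j(z^{-1})$ and $(a^z)^{1/z}=a$, the function \eqref{eqn:entry} equals the corresponding function for $b^z\otimes a^z$ evaluated at $z^{-1}$. The map $a\otimes b\mapsto b^z\otimes a^z$ preserves $W_{\leq w}$ and has determinant $\pm z^{-2m_w}$ there. Thus $\Delta_w(z)=\pm z^{-2rm_w}\Delta_w(z^{-1})$, which means $\ord_0\Delta_w=-2rm_w-\deg\Delta_w$. Consequently,
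\begin{equation}\label{eqn:twopoints}
\ord_1\Delta_w+\ord_{-1}\Delta_w\leq\deg\Delta_w-\ord_0\Delta_w=2\ell_w(\bq)+O(N_w).
\end{equation}
To estimate the left side, we may replace $b^z$ by $b$ in \eqref{eqn:entry}. Indeed, $a\otimes b\mapsto a\otimes b^z$ also preserves $W_{\leq w}$, and its determinant is a power of $z$ up to sign.

Near $z=1$, use the local coordinate $\eta=(z-z^{-1})/2$ and put $\zeta=(z+z^{-1})/2$. The vectors $a$ and $b$ are inserted at $\zeta\pm\eta$. So for $c=a\otimes b$, the entry expands as
\begin{equation*}
\eta^{-\wt c}\sum_k\eta^k\langle m',Y(J(c)_k,\zeta)Y(x_j(z),-1)m\rangle,
\end{equation*}
and each matrix coefficient here is regular at $z=1$. Lemma \ref{lem:order}, applied to $V^{\oplus r}$, yields
\begin{equation*}
\ord_1\Delta_w\geq r(\lambda_w-m_w).
\end{equation*}

Near $z=-1$, use $\eta=z+1$, so that $z^{-1}+1=\eta/z$. The entry expands as
\begin{equation*}
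\langle m',Y(Y(a,\eta)Y(b,\eta/z)x_j(z),-1)m\rangle=\eta^{-\wt c}\sum_k\eta^k\langle m',Y(\varphi^{c,j}(z)_k,-1)m\rangle,
\end{equation*}
where
\begin{equation*}
\varphi^{c,j}(z)=Y(a,1)Y(b,z^{-1})\eta^{-L_0}x_j(z)\in\overline{V}.
\end{equation*}
The components of these vectors are rational in $z$, and they all become regular at $-1$ after multiplication by one fixed power of $\eta$. So for $\tau$ outside a countable set,
\begin{equation*}
\ord_{-1}\Delta_w\geq\ell(\varphi_{\leq w}(\tau))-rm_w-O(N_w).
\end{equation*}

We insert these two estimates in \eqref{eqn:twopoints}, divide by $r$, and subtract $2m_w$ from both sides:
\begin{equation*}
(\lambda_w-2m_w)+\big(\tfrac1r\ell(\varphi_{\leq w}(\tau))-2m_w\big)\leq2\big(\tfrac1r\ell_w(\bq)-m_w\big)+O(N_w).
\end{equation*}
Now average, multiply by $t$, and apply Lemma \ref{lem:entropy} to the second term. In the limit, we get $-E+\log r-\log D_*\leq\varepsilon(\bq)$. That is, $re^{-\varepsilon(\bq)}\leq D_*e^E$.
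\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Corollary \ref{cor:lower}, Theorem \ref{thm:upper}, and \eqref{eqn:E} give
\begin{equation}\label{eqn:chain}
f(B(M))\leq\delta(B(M))\leq D_*e^E\leq D_*^2\leq D^2.
\end{equation}
For \eqref{eqn:global}, let $M$ be the direct sum of the irreducible modules $X$ in the support of $f$. By Lemma \ref{lem:BM}, each $X\otimes X'$ is a composition factor of $B(M)$.
\end{proof}

\section{\texorpdfstring{$C_2$}{C2}-cofiniteness and rationality}\label{sec:equality}

We now study equality in \eqref{eqn:chain} and complete the proofs of both theorems. For $\Lambda>0$, define a graded subspace of $V$ by
\begin{equation*}
P_\Lambda=\mathrm{span}\{J(c)_k\,|\,c\in W\text{ homogeneous},\ k\in\NN,\ 2\wt c\leq k+\Lambda\}.
\end{equation*}
We measure its codimension by
\begin{equation*}
R_\Lambda(t)=\frac{1}{H(2t)^2}\sum_{k\geq0}\dim(V/P_\Lambda)_k\,e^{-tk}.
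\end{equation*}

\subsection{The contribution of \texorpdfstring{$V/C_2(V)$}{V/C2(V)}}

The following lower bound is the key step:

\begin{prop}\label{prop:obstruction}
Suppose $V_n\not\subseteq C_2(V)$ and $0<\Lambda\leq n/2$. Then for all $t>0$,
\begin{equation*}
R_\Lambda(t)\geq e^{-2nt}\Big(\frac12-\frac{6D_t}{nt}\Big).
\end{equation*}
\end{prop}
\begin{proof}
Choose a non-zero $x\in V_n^*$ vanishing on $C_2(V)$. As $L_{-1}V\subseteq C_2(V)$, for homogeneous $a,b\in V$ and $\rho\neq0$ we have
\begin{equation}\label{eqn:invisible}
\langle x,Y(a,\rho)Y(b,-\rho)\vac\rangle=\langle x,Y(a,2\rho)b\rangle=0\qquad\text{if }\wt a+\wt b<n.
\end{equation}
Indeed, the weight-$n$ component of $Y(a,2\rho)b$ is then a multiple of $a_jb$ with $j\leq-2$.

Fix $w\in\NN$ and put
\begin{equation*}
\Theta_w=\sum_{k<2w}(2w-k)\dim V_k.
\end{equation*}
Any $\nu$ linearly independent homogeneous vectors of $V$ have total weight at least $2w\nu-\Theta_w$. Let $Z\subseteq V'$ be the initial subspace of $\{x\circ Y^\sigma(c,1)\,|\,c\in W_{\leq w}\}$. By Lemma \ref{lem:Gram}, $\dim Z=N_w$, and the weights $k$ of a homogeneous basis of $Z$ satisfy $\sum(k-2w)\leq nN_w$. The negative terms in this sum add up to at least $-\Theta_w$. Therefore
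\begin{equation}\label{eqn:heavy}
\sum_{k>2w+2n}\dim Z_k\leq\frac{nN_w+\Theta_w}{2n}.
\end{equation}

We next show that most of $Z$ annihilates $P_\Lambda$. Let $y_1,\ldots,y_\nu$ be a homogeneous basis of a graded complement of $Z\cap P_\Lambda^\perp$ in $Z$, with weights $k_1,\ldots,k_\nu$. We claim that
\begin{equation}\label{eqn:visible}
(n-\Lambda)\nu\leq\Theta_w.
\end{equation}
Choose $c_j\in W_{\leq w}$ such that $x\circ Y^\sigma(c_j,1)$ has initial term $y_j$. The $y_j$ of any one weight $k$ are linearly independent on $P_\Lambda\cap V_k$. So there are homogeneous $v_1,\ldots,v_\nu\in W$ with
\begin{equation}\label{eqn:rows}
2\wt v_i\leq k_i+\Lambda
\end{equation}
such that for each $k$, the matrix $(\langle y_j,J(v_i)\rangle)_{k_i=k_j=k}$ is invertible. The product of the determinants of these matrices is the coefficient of $\prod_i\rho_i^{k_i}$ in the polynomial
\begin{equation}\label{eqn:rho}
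\det\big(\rho_i^{k_j}\langle y_j,J(v_i)\rangle\big)_{i,j}.
\end{equation}
We can therefore fix $\rho_1,\ldots,\rho_\nu\in\CC^\times$ at which \eqref{eqn:rho} is non-zero. Consider the rational functions
\begin{equation*}
G_{ij}(z)=\big\langle x,Y^\sigma(z^{L_0}c_j,z)\,Y^\sigma(\rho_i^{L_0}v_i,\rho_i)\vac\big\rangle,\qquad\Delta=\det(G_{ij}).
\end{equation*}
The finite poles of $G_{ij}$ lie in $\{0,\pm\rho_i\}$.

At $\infty$, \eqref{eqn:scaling} gives
\begin{equation*}
G_{ij}(z)=\sum_kz^{n-k}\rho_i^k\big\langle(x\circ Y^\sigma(c_j,1))_k,J(v_i)\big\rangle\in z^{n-k_j}\big(\rho_i^{k_j}\langle y_j,J(v_i)\rangle+z^{-1}\CC[[z^{-1}]]\big).
\end{equation*}
So $\Delta\neq0$ and $\deg\Delta=\sum_j(n-k_j)$.

At $0$, we have $G_{ij}(z)=\sum_kz^k\langle x,Y^\sigma(\rho_i^{L_0}v_i,\rho_i)J(c_j)_k\rangle$. By Lemma \ref{lem:order},
\begin{equation*}
\ord_0\Delta\geq\ell(J(c_1),\ldots,J(c_\nu))\geq2w\nu-\Theta_w.
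\end{equation*}

At $\rho_i$, put $\eta=z-\rho_i$. Take homogeneous terms $a\otimes b$ of $c_j$ and $a'\otimes b'$ of $v_i$. Up to a factor which is regular at $\rho_i$, they contribute
\begin{equation*}
\big\langle x,Y(Y(a,\eta)a',\rho_i)\,Y(Y(b,-\eta)b',-\rho_i)\vac\big\rangle.
\end{equation*}
The coefficient of $\eta^s$ is a sum of two-point functions of vectors with total weight $\wt a+\wt b+\wt v_i+s$. By \eqref{eqn:invisible}, it vanishes unless $s\geq n-w-\wt v_i$. The same bound holds at $-\rho_i$, with $a'$ and $b'$ exchanged. Hence the $i$th row of $(G_{ij})$ is $(z^2-\rho_i^2)^{n-w-\wt v_i}$ times a row of Laurent polynomials in $z$.

Combining these estimates with \eqref{eqn:rows}, we find
\begin{equation*}
\sum_j(n-k_j)\geq2w\nu-\Theta_w+2\sum_i(n-w-\wt v_i)\geq-\Theta_w+\sum_i(2n-k_i-\Lambda).
\end{equation*}
This is \eqref{eqn:visible}.

Since $n-\Lambda\geq n/2$, the bounds \eqref{eqn:heavy} and \eqref{eqn:visible} give
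\begin{equation}\label{eqn:count}
\sum_{k\leq2w+2n}\dim(V/P_\Lambda)_k\geq N_w-\nu-\frac{nN_w+\Theta_w}{2n}\geq\frac{N_w}{2}-\frac{3\Theta_w}{n}.
\end{equation}
It remains to average over $w$. A given weight $k$ contributes to the left side only when $w\geq k/2-n$, so the average of the left side is at most $e^{2nt}R_\Lambda(t)$. Also, $1-e^{-2t}\leq2t$ and $\sum_{s\geq1}se^{-ts}\leq t^{-2}$, so $\langle\Theta_w\rangle_t\leq2D_t/t$. The proposition follows.
\end{proof}

\subsection{The case of equality}

We now compare Proposition \ref{prop:obstruction} with the case of equality in Jensen's inequality:

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Assume $f(B(M))=D^2$. Then $D$ is finite, and $D\geq1$ by \eqref{eqn:E}. Suppose that $V_n\not\subseteq C_2(V)$ for infinitely many $n$. For these $n$, set
\begin{equation*}
t=\frac{24D}{n},\qquad\Lambda=\frac{1+\log D}{t},
\end{equation*}
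and use this sequence of $t$ to define $\lim_t$. Since $\Lambda\leq n/2$, Proposition \ref{prop:obstruction} gives
\begin{equation}\label{eqn:positive}
\lim_tR_\Lambda(t)\geq\tfrac14e^{-48D}>0.
\end{equation}

On the other hand, equality holds throughout \eqref{eqn:chain}, so $D_*=e^E=D$. Apply the construction in the proof of Lemma \ref{lem:entropy} to the family $J(c)$, with $r=1$. This gives linearly independent vectors $s_\alpha\in V_{k_\alpha}$, where $s_\alpha$ is the initial term of an element of $J(W_{\leq e_\alpha})$. Put $\theta_\alpha=t(2e_\alpha-k_\alpha)-\log D$. By \eqref{eqn:xi},
\begin{equation*}
\lim_t\EE\,\theta=0,\qquad\lim_t\EE\,e^\theta\leq1.
\end{equation*}
Since $e^\theta-1-\theta\geq0$, it follows that $\lim_t\EE\,e^\theta=1$ and $\lim_t\EE(e^\theta-1-\theta)=0$. Moreover, $e^\theta\leq4(e^\theta-1-\theta)$ for $\theta\geq1$. So the indices with $\theta_\alpha>1$ contribute nothing to the limit of $\EE\,e^\theta$, and
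\begin{equation*}
\lim_t\frac{1}{H(2t)^2}\sum_{\theta_\alpha\leq1}e^{-tk_\alpha}=D.
\end{equation*}
The condition $\theta_\alpha\leq1$ says that $2e_\alpha\leq k_\alpha+\Lambda$, and it implies $s_\alpha\in P_\Lambda$. Therefore $\lim_tR_\Lambda(t)\leq D_*-D=0$, which contradicts \eqref{eqn:positive}.
\end{proof}

For rationality, we use two known results on a simple self-contragredient $C_2$-cofinite $V$ of CFT type. First, every finitely generated weak $V$-module is a grading-restricted generalized module of finite length, and these modules form a finite abelian category with tensor products \cite{ABD,Mi,Hu3}. Second, this category is a modular tensor category, not necessarily semisimple, and in particular it is rigid \cite[Theorem 1.3]{McR}. Its Frobenius-Perron dimension $g$ is thus additive, multiplicative, and positive on non-zero modules \cite[Section 4.5]{EGNO}. So $g$ is a fusion weight.

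\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let $X_1,\ldots,X_s$ be the irreducible modules in the support of $f$. Let $X$ be any $V$-module, and put $M=X\oplus\bigoplus_iX_i$. By Lemma \ref{lem:BM}, $B(M)'$ contains the pairwise non-isomorphic irreducible modules $X_i'\otimes X_i$, and hence it contains their direct sum. So $f(B(M))\geq D^2$, and $V$ is $C_2$-cofinite by parts (1) and (2).

We claim that $f\leq g$. Let $\gamma=f(X_i)/g(X_i)$ be the largest of the ratios. The target $Q$ of a surjective intertwining operator of type $\binom{Q}{X_i\,X_i}$ is a quotient of $X_i\boxtimes X_i$. So for suitable $Q$,
\begin{equation*}
\gamma^2g(X_i)^2=f(X_i)^2\leq f(Q)\leq\gamma g(Q)\leq\gamma g(X_i)^2,
\end{equation*}
and $\gamma\leq1$ as claimed. Applying part (1) to $g$, we get
\begin{equation*}
g(B(M))\leq D^2=\sum_if(X_i)f(X_i')\leq\sum_ig(X_i)g(X_i').
\end{equation*}
Since $g$ is positive, $B(M)$ has no further composition factors. Thus $B(M)'=\bigoplus_iX_i'\otimes X_i$.

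Regard $B(M)'$ as a $V$-module through the second tensor factor, so that it is a direct sum of copies of the $X_i$. For $m'\in M'$, the map $m\mapsto m'\otimes m+K$ is a $V$-homomorphism $M\to B(M)'$. These maps have no common kernel, because $\langle m',m\rangle=0$ whenever $m'\otimes m\in K$. As $M$ has finite length, finitely many of them embed $M$ in a direct sum of copies of $B(M)'$. So $X$ is a direct sum of copies of the $X_i$. Every weak module is the sum of its finitely generated submodules, and is therefore also such a direct sum.
\end{proof}

\subsection{The Verlinde formula}

Finally, we check that the hypotheses of Theorem \ref{thm:Verlinde} give equality in \eqref{eqn:global}:

\begin{proof}[Proof of Theorem \ref{thm:Verlinde}]
Let $h_i$ be the lowest conformal weight of $M_i$, and put $H_i(t)=\sum_n\dim(M_i)_{h_i+n}\,e^{-tn}$. Let $\mu=\dim(M_o)_{h_o}\geq1$ and $G=4\pi^2(c/24-h_o)$. Taking $\tau=2\pi\sqrt{-1}/t$ in hypothesis (1) and using hypothesis (3), we find
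\begin{equation*}
\lim_{t\to0^+}e^{-G/t}H_i(t)=\mu S_{io}.
\end{equation*}
As $S_{0o}\neq0$, this shows that
\begin{equation*}
D=\frac{1}{\mu S_{0o}},\qquad f_i:=\frac{S_{io}}{S_{0o}}=\lim_{t\to0^+}\frac{H_i(t)}{H(t)}\geq0.
\end{equation*}
Our assumptions on $S$ imply $\sum_kS_{k'l}S_{ko}=\delta_{lo}$. With hypothesis (2), this yields
\begin{equation*}
\sum_kN_{ij}^kf_k=f_if_j,\qquad\sum_if_if_{i'}=\frac{1}{S_{0o}^2}=\mu^2D^2.
\end{equation*}
Now choose a basis of each space of intertwining operators of type $\binom{M_k}{M_i\,M_j}$. Together, these give an intertwining operator with target $Q=\bigoplus_kM_k^{\oplus N_{ij}^k}$. It is surjective, since otherwise a non-zero homomorphism $Q\to M_k$ would annihilate its image and give a linear relation among the basis elements. So $f(M_i)=f_i$ defines a fusion weight with $\sum_if_if_{i'}\geq D^2$. By Theorem \ref{thm:main}(1), equality holds in \eqref{eqn:global}, and Theorem \ref{thm:main}(3) completes the proof.
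\end{proof}

\begin{rem}
The proof uses only the leading asymptotics of characters and a \emph{lower} bound on fusion rules. So to prove that $V$ is strongly rational, it is enough to construct sufficiently many modules and intertwining operators. No classification of modules is needed beforehand.
\end{rem}

\begin{rem}
Modularity of the vacuum character alone does not imply $C_2$-cofiniteness. The simple affine vertex operator algebra $L_{-4/3}(\mathfrak{sl}_2)$ is not $C_2$-cofinite, although its character is the modular function $\eta(3\tau)^3/\eta(\tau)^3$ \cite{KW}. In this case $D^2=27$, while the algebra is its own only irreducible ordinary module, so \eqref{eqn:global} is strict.
\end{rem}

\begin{rem}
Theorem \ref{thm:main}(2) is intended for logarithmic theories. For the triplet algebra $\cW(p)$, the character formula of \cite{AM} gives $D^2=2p^3$. By the fusion rules and Loewy diagrams in \cite[Section 7]{MY}, the irreducible module $\cW_{r,s}$ ($r=1,2$, $1\leq s\leq p$) has Frobenius-Perron dimension $s$. Its projective cover $\mathcal{R}_{r,s}$ has dimension $2p$ if $s<p$ and dimension $p$ if $s=p$. So \eqref{eqn:global} is strict, but the non-semisimple global dimension $\sum_{r,s}g(\cW_{r,s})g(\mathcal{R}_{r,s})=2p^3$ again equals $D^2$.
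\end{rem}

\begin{thebibliography}{DRXZ}

\bibitem[ABD]{ABD}
T. Abe, G. Buhl and C. Dong, Rationality, regularity, and $C_2$-cofiniteness, \textit{Trans. Amer. Math. Soc.} \textbf{356} (2004), 3391--3402.

\bibitem[AM]{AM}
D. Adamovi\'{c} and A. Milas, On the triplet vertex algebra $\cW(p)$, \textit{Adv. Math.} \textbf{217} (2008), 2664--2699.

\bibitem[BDM]{BDM}
K. Barron, C. Dong and G. Mason, Twisted sectors for tensor product vertex operator algebras associated to permutation groups, \textit{Comm. Math. Phys.} \textbf{227} (2002), 349--384.

\bibitem[CPG]{CPG}
\textit{Chiral primary growth and Virasoro symmetry in two dimensions}, preprint, arXiv:2612.50935.

\bibitem[DGRZ]{DGRZ}
C. Dong, X. Gao, L. Ren and Y. Zhu, Zhu's algebra and $C_2$-cofiniteness of vertex operator algebras, arXiv:2612.50767.

\bibitem[DJX]{DJX}
C. Dong, X. Jiao and F. Xu, Quantum dimensions and quantum Galois theory, \textit{Trans. Amer. Math. Soc.} \textbf{365} (2013), 6441--6469.

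\bibitem[DRXZ]{DRXZ}
C. Dong, L. Ren, F. Xu and Y. Zhu, The equivalence of rationality and $C_2$-cofiniteness for unitary vertex operator algebras, arXiv:2612.44915.

\bibitem[EGNO]{EGNO}
P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \textit{Tensor Categories}, Mathematical Surveys and Monographs, \textbf{205}, Amer. Math. Soc., Providence, RI, 2015.

\bibitem[FHL]{FHL}
I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, \textit{Mem. Amer. Math. Soc.} \textbf{104} (1993), no. 494.

\bibitem[Hu1]{Hu1}
Y.-Z. Huang, Vertex operator algebras and the Verlinde conjecture, \textit{Commun. Contemp. Math.} \textbf{10} (2008), 103--154.

\bibitem[Hu2]{Hu2}
Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, \textit{Commun. Contemp. Math.} \textbf{10} (2008), suppl. 1, 871--911.

\bibitem[Hu3]{Hu3}
Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, \textit{J. Pure Appl. Algebra} \textbf{213} (2009), 458--475.

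\bibitem[HLZ]{HLZ}
Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory for generalized modules for a conformal vertex algebra, III: Intertwining maps and tensor product bifunctors, arXiv:1012.4197.

\bibitem[KW]{KW}
V. Kac and M. Wakimoto, A remark on boundary level admissible representations, \textit{C. R. Math. Acad. Sci. Paris} \textbf{355} (2017), 128--132.

\bibitem[KL]{KL}
Y. Kawahigashi and R. Longo, Noncommutative spectral invariants and black hole entropy, \textit{Comm. Math. Phys.} \textbf{257} (2005), 193--225.

\bibitem[KLM]{KLM}
Y. Kawahigashi, R. Longo and M. M\"{u}ger, Multi-interval subfactors and modularity of representations in conformal field theory, \textit{Comm. Math. Phys.} \textbf{219} (2001), 631--669.

\bibitem[Li]{Li}
H. Li, Regular representations of vertex operator algebras, \textit{Commun. Contemp. Math.} \textbf{4} (2002), 639--683.

\bibitem[Liu]{Liu}
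Liu, Rational vertex operator algebras with $C_1$-cofinite modules, arXiv:2612.33254.

\bibitem[LX]{LX}
R. Longo and F. Xu, Topological sectors and a dichotomy in conformal field theory, \textit{Comm. Math. Phys.} \textbf{251} (2004), 321--364.

\bibitem[McR]{McR}
R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

\bibitem[MY]{MY}
R. McRae and J. Yang, Structure of Virasoro tensor categories at central charge $13-6p-6p^{-1}$ for integers $p>1$, arXiv:2011.02170.

\bibitem[Mi]{Mi}
M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, \textit{Duke Math. J.} \textbf{122} (2004), 51--91.

\bibitem[MS]{MS}
G. Moore and N. Seiberg, Classical and quantum conformal field theory, \textit{Comm. Math. Phys.} \textbf{123} (1989), 177--254.

\bibitem[Ve]{Ve}
E. Verlinde, Fusion rules and modular transformations in 2D conformal field theory, \textit{Nuclear Phys. B} \textbf{300} (1988), 360--376.

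\bibitem[WY]{WY}
H. Wang and J. Yang, Equivalence between rationality and modular invariance under $C_2$-cofiniteness, arXiv:2610.36565.

\bibitem[Zh]{Zh}
Y. Zhu, Modular invariance of characters of vertex operator algebras, \textit{J. Amer. Math. Soc.} \textbf{9} (1996), 237--302.

\end{thebibliography}
\end{document}
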